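\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Remark}[Theorem]{Remark}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\x{\mathbf{x}}
\def\y{\mathbf{y}}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Optimal rate for path-dependent stochastic control]{The optimal rate of convergence of a probabilistic scheme for path-dependent stochastic control problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal convergence exponent of the scheme of Fahim, Touzi and Warin for path-dependent stochastic control problems with Lipschitz data. Tan [\emph{Ann. Appl. Probab.} \textbf{24} (2014) 1803--1834] proved the rate $h^{1/8-\eps}$ when the coefficients do not depend on the state. We prove the rate $h^{8/17-\eps}$ for path-dependent coefficients and an arbitrary compact control set, and we show by a two-dimensional example that the exponent $8/17$ cannot be increased. As a step of the proof, we show that piecewise constant controls approximate the value at the rate $h^{1/2-\eps}$, even for degenerate diffusions. The exponent previously known in the Markovian case was $1/4$.
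\end{abstract}

\maketitle

\section{Introduction}

When the volatility of a diffusion is controlled and the data are only Lipschitz, the value function is too rough for the error of a time discretization to be read off a Taylor expansion. For Markovian problems the usual remedy is Krylov's method of shaking the coefficients \cite{K99,K00}. For controls which are constant on intervals of length $h$, it gave the rate $h^{1/6}$ in \cite{K99}, which Jakobsen, Picarelli and Reisinger \cite{JPR} improved to $h^{1/4}$. Picarelli and Reisinger \cite{PR} gave schemes with order close to $1/2$ on one side and $1/4$ on the other. More is known in some nondegenerate cases. For elliptic finite difference schemes, Krylov \cite{K14} obtained the order $2/3$ in the space mesh, which corresponds to $h^{1/3}$. For Peng's central limit theorem in dimension one, Song \cite{Song} recently obtained $h^{1/2}\log(1/h)$.

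Fahim, Touzi and Warin \cite{FTW} introduced a scheme suited to Monte Carlo simulation, with a two-sided rate $h^{1/10}$. Tan \cite{Tan} identified it with a discrete-time control problem and extended it to path-dependent data. Following Dolinsky's work \cite{Dol} on $G$-expectations, he obtained the rate $h^{1/8-\eps}$, or $h^{1/8}$ for bounded rewards, from a strong invariance principle. This requires coefficients which do not depend on the state, a convex control set and a running reward which is linear in the control. Other work on path-dependent problems includes Fischer and Nappo \cite{FN} on delay equations, and Zhang and Zhuo \cite{ZZ} and Ren and Tan \cite{RT} on monotone schemes. Bokanowski, Chassagneux, Li and Reisinger \cite{BCLR} proved the rate $h^{1/4}$ for the Euler scheme in path-dependent McKean--Vlasov problems with uncontrolled volatility.

We prove that the scheme of \cite{FTW,Tan} converges at the rate $h^{8/17-\eps}$, without any of the three restrictions just mentioned, and that the exponent $8/17$ is optimal. We also prove the rate $h^{1/2-\eps}$ for the Euler scheme and for piecewise constant controls.

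We keep the shaking of coefficients and add three arguments. First, we minimize the shaken value function over all histories in a tube of radius $r$ around a given controlled process. This produces a random supersolution which is a function of the current position, and which can be mollified. (Regularization by optimizing over paths is used for comparison principles by Ren, Touzi and Zhang \cite{RTZ}.) Second, the defect of a supersolution is nonnegative, so after Gaussian smoothing it controls its own derivatives. Third, along a nearly optimal process this defect is small. The derivatives of the supersolution are then close to martingales, and energy estimates replace the worst-case bound $r^{-3}$ for the fourth derivative by the average bound $r^{-9/8}$. The error is of order $r+hr^{-9/8}$, which leads to $r=h^{8/17}$.

Section \ref{s2} contains the setting and the results. In Section \ref{s3} we construct the supersolutions. The upper bounds are proved in Section \ref{s4} and the lower bound in Section \ref{s5}. A transport estimate for the transition law of the scheme is left to the Appendix.

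\emph{Notation.} Let $\Omega^d:=C([0,T],\R^d)$, with the uniform norm $|\x|$, and let $\x^t:=\x_{\cdot\wedge t}$. For matrices, $A\cdot B:=\Tr(AB^\top)$. We put $h:=T/n$, $t_k:=kh$ and $\ell:=\log n$. For $\omega\in(\R^d)^{k+1}$ we put $|\omega|:=\max_i|\omega_i|$, and $\widehat\omega$ is the linear interpolation of $\omega$, kept constant after $t_k$. The quadratic Wasserstein distance is $\mathcal W_2$, and $\E_k$ is conditional expectation given the past at time $t_k$. Constants never depend on $n$. We write $a\lesssim b$ if $a\le C\ell^Cb$ for some constant $C$.

\section{The control problem and its approximations}\label{s2}

\subsection{The control problem}

Let $W$ be a $d$-dimensional Brownian motion and $E$ a compact metric space. Let $\mathcal U$ be the set of $E$-valued processes which are progressively measurable for the filtration of $W$. We consider
\begin{gather*}
dX^\nu_t=\mu(t,X^\nu,\nu_t)\,dt+\sigma(t,X^\nu,\nu_t)\,dW_t,\qquad X^\nu_0=x_0\in\R^d,\\
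V:=\sup_{\nu\in\mathcal U}\mathcal J(\nu),\qquad
\mathcal J(\nu):=\E\Big[\int_0^TL(t,X^\nu,\nu_t)\,dt+\Phi(X^\nu)\Big].
\end{gather*}

\begin{Assumption}\label{A1}
The functions $\mu,\sigma,L$ are continuous on $[0,T]\times\Omega^d\times E$, and $\mu,\sigma$ are bounded. With $\delta:=|t-s|^{1/2}+|\x^t-\y^s|$, we have
\begin{gather*}
|\mu(t,\x,u)-\mu(s,\y,u)|+|\sigma(t,\x,u)-\sigma(s,\y,u)|\le C\delta,\\
|L(t,\x,u)-L(s,\y,u)|\le Ce^{C(|\x|+|\y|)}\delta,\qquad
|\Phi(\x)-\Phi(\y)|\le Ce^{C(|\x|+|\y|)}|\x-\y|.
\end{gather*}
\end{Assumption}

\subsection{The numerical schemes}

Fix a matrix-valued function $\sigma_0$ such that $|\sigma_0(t,\x)-\sigma_0(t,\y)|\le C|\x^t-\y^t|$ and $a_0:=\sigma_0\sigma_0^\top$ is uniformly positive definite. Put $a_u(t,\x):=\sigma\sigma^\top(t,\x,u)-a_0(t,\x)$ and
\[
G(t,\x,\gamma,p):=\sup_{u\in E}\big\{L(t,\x,u)+\tfrac12a_u(t,\x)\cdot\gamma+\mu(t,\x,u)\cdot p\big\}.
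\]
Let $X^0_0:=x_0$ and $X^0_{k+1}:=X^0_k+\sigma_{0,k}\Delta W_{k+1}$, where $\sigma_{0,k}:=\sigma_0(t_k,\widehat X^0)$ and $\Delta W_{k+1}:=W_{t_{k+1}}-W_{t_k}$. The scheme of \cite{FTW,Tan} is
\begin{equation}\label{scheme}
Y^h_n:=\Phi(\widehat X^0),\qquad Y^h_k:=\E_k[Y^h_{k+1}]+hG(t_k,\widehat X^0,\Gamma^h_k,Z^h_k),
\end{equation}
where
\[
Z^h_k:=\E_k\Big[Y^h_{k+1}\sigma_{0,k}^{-\top}\frac{\Delta W_{k+1}}h\Big],\qquad
\Gamma^h_k:=\E_k\Big[Y^h_{k+1}\sigma_{0,k}^{-\top}\frac{\Delta W_{k+1}\Delta W_{k+1}^\top-hI_d}{h^2}\sigma_{0,k}^{-1}\Big].
\]
For this scheme we impose the monotonicity condition of \cite[Assumption 2.3]{Tan}.

\begin{Assumption}\label{A2}
We have $a_u\ge0$ everywhere,
\[
c_G:=\inf_{t,\x,u}\big(1-\tfrac12a_u\cdot a_0^{-1}\big)\ge0,\qquad
m_G:=\inf_{t,\x,u}\ \inf_{w\in\R^d}\big(\tfrac12w^\top a_uw+\mu\cdot w\big)>-\infty,
\]
and $c_G>0$ if $m_G<0$. We put $h_0:=c_G/|m_G|$ if $m_G<0$, and $h_0:=T$ if $m_G=0$.
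\end{Assumption}

We use two further approximations. The first, $V^h_{\rm pc}$, is the supremum of $\mathcal J(\nu)$ over the controls which are constant on each $[t_k,t_{k+1})$. The second, $V^h_{\rm E}$, is the supremum of
\begin{equation}\label{reward}
\E\Big[\sum_{k<n}hL(t_k,\widehat X,\nu_k)+\Phi(\widehat X)\Big]
\end{equation}
over Borel feedbacks $\nu_k=\nu_k(X_0,\dots,X_k)$, for the Euler chain
\[
X_0=x_0,\qquad X_{k+1}=X_k+h\mu(t_k,\widehat X,\nu_k)+\sigma(t_k,\widehat X,\nu_k)\Delta W_{k+1}.
\]

\subsection{The convergence results}

\begin{Theorem}\label{T1}
Under Assumptions \ref{A1} and \ref{A2}, for every $\eps>0$,
\[
|Y^h_0-V|\le C_\eps h^{8/17-\eps}\qquad\text{for all }h\le h_0 .
\]
\end{Theorem}

\begin{Theorem}\label{T2}
Let $d=2$, $T=1$, $x_0=0$, $E=[0,1]$, $\mu=0$, $L=0$, $\sigma_0=I_2$ and $\sigma(u)=\operatorname{diag}(\sqrt2,\sqrt{1+u})$. There is a bounded Lipschitz function $\Phi$ on $\Omega^2$, independent of $h$, such that
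\[
\limsup_{h\to0}h^{-\theta}|Y^h_0-V|=\infty\qquad\text{for every }\theta>8/17 .
\]
\end{Theorem}

\begin{Theorem}\label{T3}
Under Assumption \ref{A1} alone, for every $\eps>0$,
\[
|V-V^h_{\rm E}|+|V-V^h_{\rm pc}|\le C_\eps h^{1/2-\eps}.
\]
\end{Theorem}

\begin{Remark}
The hypotheses of \cite[Theorem 2.8]{Tan} imply those of Theorem \ref{T1}, and they hold in the example of Theorem \ref{T2}. So $8/17$ is also the optimal exponent in the setting of that theorem, in every dimension $d\ge2$ (add unused Brownian coordinates). We do not determine the optimal exponent for $d=1$ or for Markovian data, nor whether $\eps$ can be removed.
\end{Remark}

\begin{Remark}
The exponent $1/2$ is optimal for $V^h_{\rm E}$. Take $X=W$ in dimension one, $L=0$ and $\Phi(\x)=\max_t\x_t$. Spitzer's formula gives $V^h_{\rm E}=\sqrt{h/2\pi}\sum_{k=1}^nk^{-1/2}\le V-\sqrt{h/2\pi}$. The provable order $1/4$ for $V^h_{\rm pc}$ is described in \cite{JPR} as optimal in the setting of that paper. By Theorem \ref{T3}, it is not a lower bound for the error itself.
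\end{Remark}

In the proofs we take $T=1$, which is a linear change of time, and we assume that $n$ is large.

\section{Discrete-time control problems and their supersolutions}\label{s3}

\subsection{Stable schemes}

For $\omega\in(\R^d)^{k+1}$, write $\mu_k(\omega,u):=\mu(t_k,\widehat\omega,u)$, and define $\sigma_k$ and $L_k$ likewise. For a process $X$, the argument $(X_0,\dots,X_k)$ is abbreviated to $X$.

\begin{Definition}
A \emph{stable scheme} $K$ is given, for each large $n$, by probability measures $K_k(\omega,u)$ on $\R^d$, $0\le k<n$. They are weakly continuous in $(\omega,u)\in(\R^d)^{k+1}\times E$, have mean $h\mu_k(\omega,u)$, and satisfy
\begin{gather}
\int e^{c\cdot z}K_k(\omega,u;dz)\le e^{Ch(1+|c|^2)}\qquad(c\in\R^d),\label{K1}\\
\mathcal W_2\big(K_k(\omega,u),K_k(\omega',u)\big)\le C\sqrt h\,|\omega-\omega'|.\label{K2}
\end{gather}
The scheme is \emph{nondegenerate} if all its covariance matrices are at least $C^{-1}hI_d$.
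\end{Definition}

Taking $|c|=h^{-1/2}$ in \eqref{K1} shows that the $p$th absolute moments are at most $C_ph^{p/2}$. For $r\ge0$, define the shaken value functions by $v^r_n(\omega):=\Phi(\widehat\omega)$ and
\begin{equation}\label{shaken}
v^r_k(\omega):=\sup_{u\in E,\ |\omega'-\omega|\le r}\Big\{hL_k(\omega',u)+\int v^r_{k+1}(\omega,\omega_k+z)K_k(\omega',u;dz)\Big\}.
\end{equation}
By induction they are continuous and of exponential growth. Put $V(K):=v^0_0(x_0)$. By dynamic programming, $V(K)$ is the maximum of \eqref{reward} over Borel feedbacks, for the chain whose increment $X_{k+1}-X_k$ has conditional law $K_k(X,\nu_k)$.

The Gaussian laws $K^{\rm E}_k:=N(h\mu_k,h\sigma_k\sigma_k^\top)$ form a stable scheme, and $V(K^{\rm E})=V^h_{\rm E}$. Next, evaluate all coefficients at $(t_k,\widehat\omega,u)$, and let $K^{\rm F}_k(\omega,u)$ be the law of $\sqrt h\sigma_0\zeta$, where $\zeta$ has density
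\begin{equation}\label{density}
p(x):=1+\sqrt h\,\beta\cdot x+\tfrac12(x^\top Ax-\Tr A),\qquad \beta:=\sigma_0^{-1}\mu,\quad A:=\sigma_0^{-1}a_u\sigma_0^{-\top},
\end{equation}
with respect to $N(0,I_d)$. Under Assumption \ref{A2}, $p\ge c_G+hm_G\ge0$. Inserting the definitions of $G$, $Z^h$ and $\Gamma^h$ turns \eqref{scheme} into \eqref{shaken} with $r=0$. Thus $Y^h_0=V(K^{\rm F})$, which is the interpretation found in \cite[Section 3]{Tan}.

\begin{Lemma}\label{LF}
Under Assumptions \ref{A1} and \ref{A2}, the schemes $K^{\rm F}$ and $K^{\rm E}$ are stable and nondegenerate. Their moments of orders two and three differ by at most $Ch^2$.
\end{Lemma}

The proof is in the Appendix.

\subsection{Reduction to bounded rewards}\label{reduction}

Let $\chi$ be the projection of $\R^d$ onto the ball of radius $\ell^{2/3}$. Replace $\x$ by $\chi\circ\x$ in $L$ and $\Phi$. By \eqref{K1}, the process $\exp(c\cdot X_k-Ct_k(1+|c|^2))$ is a supermartingale for every controlled chain. Hence $\P(\max_k|X_k|>a)\le Ce^{-a^2/C}$, and the same bound holds for $|X^\nu|$, uniformly in $\nu$. The replacement therefore changes all the values under consideration by $O(h)$. Now divide the new rewards by $Ce^{C\ell^{2/3}}$. This factor is $O(h^{-\eps})$ for every $\eps>0$, and the values are positively homogeneous in the rewards.

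Until the end of Section \ref{s4} we may thus assume that $|L|,|\Phi|\le1$, and that Assumption \ref{A1} holds with $1$ in place of $Ce^{C(|\x|+|\y|)}$. The rewards may depend on $n$.

\subsection{Two technical lemmas}

Fix a stable scheme $K$.

\begin{Lemma}\label{Lstab}
For all $r\ge0$, we have $|v^r_k(\omega)-v^0_k(\tilde\omega)|\le C\,(r\vee|\omega-\tilde\omega|)$.
\end{Lemma}

\begin{proof}
We use a function of the type found in pathwise proofs of Doob's inequality,
\[
F_m(x):=|x|^2+(m-|x|)_+^2=\min_{|y|\ge m}\big(|x|^2+|x-y|^2\big)\ge m^2/2 .
\]
Put $m:=r\vee|\omega-\tilde\omega|$ and $x:=\omega_k-\tilde\omega_k$. We prove by backward induction that
\[
|v^r_k(\omega)-v^0_k(\tilde\omega)|\le b_k\sqrt{F_m(x)},\qquad b_n:=\sqrt2,\quad b_k:=(1+Ch)b_{k+1}+Ch .
\]
This suffices, because the $b_k$ are bounded and $F_m(x)\le m^2$ for $|x|\le m$.

The case $k=n$ is clear. For $k<n$, fix $u$ and $\omega'$ with $|\omega'-\omega|\le r$. Then $|\omega'-\tilde\omega|\le2m$. Couple $z\sim K_k(\omega',u)$ and $\tilde z\sim K_k(\tilde\omega,u)$ optimally. The difference $\xi:=z-\tilde z$ satisfies $|\E\xi|\le Chm$ and $\E|\xi|^2\le Chm^2$. If $y$ attains the minimum in $F_m(x)$, then $|y|=m$ and
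\[
\E F_m(x+\xi)\le F_m(x)+2(2x-y)\cdot\E\xi+2\E|\xi|^2\le(1+Ch)F_m(x).
\]
At the next step $m$ becomes $m':=m\vee|x+\xi|$, and $F_{m'}(x+\xi)=F_m(x+\xi)$. The running rewards differ by at most $2hm$. Jensen's inequality and the supremum over $(u,\omega')$ complete the induction.
\end{proof}

We let a kernel act on functions by $K_k(\omega,u)f(y):=\int f(y+z)K_k(\omega,u;dz)$. Derivatives $D^j$ are always taken in $y$, with the history held fixed.

\begin{Lemma}\label{Ltube}
Let $(X_k)_{0\le k\le n}$ be any process with $X_0=x_0$, and let $0<r\le2$. There are random smooth functions $g^r_k$ on $\R^d$, with $g^r_k$ determined by $X_0,\dots,X_{k-1}$, such that
\begin{equation}\label{g1}
\sup_y|g^r_k(y)-v^0_k(X_0,\dots,X_{k-1},y)|\le Cr,\qquad \|D^jg^r_k\|_\infty\le C_j\,r(\ell/r)^j\quad(j\ge1).
\end{equation}
Moreover, for $k<n$ and $u\in E$, put
\[
R^r_{k,u}:=g^r_k-hL_k(X,u)-K_k(X,u)g^r_{k+1},\qquad \rho^r_{k,u}:=R^r_{k,u}(X_k)+h^2 .
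\]
Then
\begin{equation}\label{g2}
\rho^r_{k,u}\ge0,\qquad |D^jR^r_{k,u}(X_k)|\le C_j(\ell^2/r)^j\rho^r_{k,u}\quad(j\ge0).
\end{equation}
\end{Lemma}

\begin{proof}
Define
\[
w_k(y):=\min\big\{v^r_k(\omega_0,\dots,\omega_{k-1},y):\ |\omega_i-X_i|\le r\text{ for all }i<k\big\}.
\]
This is a continuous function of $(X_0,\dots,X_{k-1},y)$, bounded by $2$. Let $\varphi$ be the density of $N(0,(r/\ell)^2I_d)$, and put $g^r_k:=w_k*\varphi$. By Lemma \ref{Lstab}, $w_k$ is within $Cr$ of the $C$-Lipschitz function $v^0_k(X_0,\dots,X_{k-1},\cdot)$. This gives \eqref{g1}.

Let $|y-X_k|\le r$, and let $\omega=(\omega_0,\dots,\omega_{k-1},y)$ attain the minimum in $w_k(y)$. We may take $\omega'=(X_0,\dots,X_k)$ in \eqref{shaken}, and we have $v^r_{k+1}(\omega,y+z)\ge w_{k+1}(y+z)$ for all $z$. Hence the bounded function
\[
q:=w_k-hL_k(X,u)-K_k(X,u)w_{k+1}
\]
is nonnegative on the ball $B$ of center $X_k$ and radius $r$.

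We have $R^r_{k,u}=q*\varphi$ and $|D^j\varphi(z)|\le C_j(\ell/r)^j(1+\ell|z|/r)^j\varphi(z)$. Put $I:=((q1_B)*\varphi)(X_k)\ge0$. The contribution of $q1_B$ to $|D^jR^r_{k,u}(X_k)|$ is at most $C_j(\ell^2/r)^jI$. That of $q1_{B^c}$ is at most $C_j(\ell/r)^je^{-\ell^2/4}$. The case $j=0$ shows that $\rho^r_{k,u}\ge I+h^2/2$ for large $n$, and \eqref{g2} follows.
\end{proof}

\section{Proofs of the upper bounds}\label{s4}

\subsection{Proof of Theorem \ref{T3}}

Given $\nu\in\mathcal U$, we freeze the time and the path in the coefficients, but not the control. Let $\bar X_0=x_0$, $X_k:=\bar X_{t_k}$ and
\begin{gather*}
d\bar X_t=\mu_k(X,\nu_t)\,dt+\sigma_k(X,\nu_t)\,dW_t\qquad(t_k\le t<t_{k+1}),\\
\bar{\mathcal J}(\nu):=\E\Big[\sum_{k<n}\int_{t_k}^{t_{k+1}}L_k(X,\nu_t)\,dt+\Phi(\widehat X)\Big].
\end{gather*}
Since the coefficients are bounded, the largest oscillation of $\bar X$ over a grid interval has $L^2$ norm at most $C\sqrt{h\ell}$. The inequalities of Doob and Gronwall then give $\E|X^\nu-\bar X|^2\le Ch\ell$, so that
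\begin{equation}\label{freeze}
|\mathcal J(\nu)-\bar{\mathcal J}(\nu)|\le C\sqrt{h\ell}.
\end{equation}
A feedback for the Euler chain defines a piecewise constant $\nu\in\mathcal U$ for which $\bar{\mathcal J}(\nu)$ equals \eqref{reward}. Thus $V^h_{\rm E}-C\sqrt{h\ell}\le V^h_{\rm pc}\le V$. By \eqref{freeze}, it remains to prove the following.

\begin{Proposition}
For $0<\eps<1/2$ and all $\nu\in\mathcal U$, we have $\bar{\mathcal J}(\nu)\le V^h_{\rm E}+C_\eps h^{1/2-\eps}$.
\end{Proposition}

\begin{proof}
Apply Lemma \ref{Ltube} to $K^{\rm E}$ and $X$, with $r:=h^{1/2-\eps}$. Fix an integer $N\ge2/\eps$. Constants may depend on $\eps$ and $N$. We claim that
\begin{equation}\label{onestep}
\E_k\Big[g^r_{k+1}(X_{k+1})+\int_{t_k}^{t_{k+1}}L_k(X,\nu_t)\,dt\Big]\le g^r_k(X_k)+C\ell^Nh^2 .
\end{equation}
Summing over $k$ and using \eqref{g1} at $k=0$ and $k=n$ then proves the proposition.

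Fix $k$. Write $x:=X_k$, $g:=g^r_{k+1}$, $L_u:=L_k(X,u)$, $R_u:=R^r_{k,u}$ and $\rho_u:=\rho^r_{k,u}$. Let $P^u_t$ be the semigroup generated by
\[
\mathcal L^u:=\mu_k(X,u)\cdot D+\tfrac12\sigma_k\sigma_k^\top(X,u)\cdot D^2 .
\]
All these objects are known at time $t_k$. The operators have constant coefficients, so they commute. Choose measurably a minimizer of the continuous function $u\mapsto\rho_u$, and denote it by $*$. Put
\[
\psi_u:=h\big[(\mathcal L^u-\mathcal L^*)g+L_u-L_*\big],\qquad \Pi_u:=\frac1h\int_0^hP^u_sP^*_{h-s}\,ds .
\]
Differentiating $P^u_sP^*_{h-s}g$ in $s$ gives
\begin{equation}\label{duhamel}
\Pi_u\psi_u=R_*-R_u .
\end{equation}

Put $\alpha_j:=h^{j/2}|D^j\psi_u(x)|$ and $\eta_u:=\ell^2h^\eps\rho_u+h^2$. By \eqref{g1},
\[
h^{N/2}\|D^N\psi_u\|_\infty\le C(\ell h^\eps)^{N+2}\le Ch^2 .
\]
The operator $\Pi_u$ averages over translations whose $i$th absolute moment is $O(h^{i/2})$. So Taylor's formula gives
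\begin{equation}\label{invert}
h^{j/2}|D^j\psi_u(x)-D^j\Pi_u\psi_u(x)|\le C\sum_{j<i<N}\alpha_i+Ch^2\qquad(0\le j<N).
\end{equation}
By \eqref{duhamel}, \eqref{g2} and $\rho_*\le\rho_u$, we have $h^{j/2}|D^j\Pi_u\psi_u(x)|\le C\eta_u$ for $1\le j<N$. Downward induction in \eqref{invert} gives $\alpha_j\le C\eta_u$ for these $j$. The case $j=0$ then gives $\psi_u(x)\le\rho_*-\rho_u+C\eta_u$. By Taylor's formula again,
\[
P^*_s\psi_u(x+z)\le\rho_*-\rho_u+C(1+|z|/\sqrt h)^N\eta_u\qquad(0\le s\le h,\ z\in\R^d).
\]
Since $\rho_u\ge0$ and $\ell^{N+2}h^\eps\to0$, it follows that for large $n$ and all $u$,
\begin{equation}\label{absorb}
P^*_s\psi_u(x+z)\le\rho_*+C\ell^Nh^2\qquad\text{if }|z|\le\ell\sqrt h .
\end{equation}

By It\^o's formula for $P^*_{t_{k+1}-t}g(\bar X_t)$, the left side of \eqref{onestep} equals
\[
P^*_hg(x)+hL_*+\frac1h\E_k\int_{t_k}^{t_{k+1}}P^*_{t_{k+1}-t}\psi_{\nu_t}(\bar X_t)\,dt .
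\]
The first two terms add up to $g^r_k(x)-\rho_*+h^2$. We have $\|\psi_u\|_\infty\le C$, and the event $|\bar X_t-x|>\ell\sqrt h$ has conditional probability at most $Ce^{-\ell^2/C}$. So by \eqref{absorb} the last term is at most $\rho_*+C\ell^Nh^2$. This proves \eqref{onestep}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

By Theorem \ref{T3}, we only need to compare $K^{\rm F}$ with $K^{\rm E}$. We use the following discrete form of a classical estimate based on the It\^o--Tanaka formula.

\begin{Lemma}\label{Lenergy}
Let $(U_k)_{0\le k\le n}$ be a real adapted process with $|U_k|\le M$, where $M>0$. Put
\[
S:=M+\sum_{k<n}\E|\E_kU_{k+1}-U_k|,\qquad \lambda:=hM+h\sum_{k<n}\E|U_{k+1}| .
\]
Then $h\sum_{k<n}\E|U_{k+1}-\E_kU_{k+1}|\le C\sqrt{\ell hS\lambda}$.
\end{Lemma}

\begin{proof}
Let $F(0)=F'(0)=0$ and $F''(x)=(hM+|x|)^{-1}$. On $[-M,M]$ we have $|F'|\le2\ell$ and $0\le F\le2\ell M$. Put $\xi_k:=U_{k+1}-\E_kU_{k+1}$ and $b_k:=hM+|U_{k+1}|+|\E_kU_{k+1}|$. Taylor's formula gives
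\[
\tfrac12\E_k[\xi_k^2/b_k]\le\E_kF(U_{k+1})-F(\E_kU_{k+1})\le\E_kF(U_{k+1})-F(U_k)+2\ell|\E_kU_{k+1}-U_k| .
\]
Hence $\sum_k\E[\xi_k^2/b_k]\le4\ell S$. Since $h\sum_k\E b_k\le2\lambda$, the Cauchy--Schwarz inequality gives the claim.
\end{proof}

\begin{Proposition}\label{Pcomp}
Let $Q$ and $K$ be stable schemes whose moments of orders two and three differ by at most $Ch^2$. If $Q$ is nondegenerate, then $V(Q)\le V(K)+C_\eps h^{8/17-\eps}$ for every $\eps>0$.
\end{Proposition}

\begin{proof}
We consider only those $n$ for which $V(Q)\ge V(K)$, and we may assume that there are infinitely many. Let $(X,\nu)$ be an optimal chain for $Q$, and write $Q_k:=Q_k(X,\nu_k)$ and $K_k:=K_k(X,\nu_k)$. Let $g^r_k$ be given by Lemma \ref{Ltube} for the scheme $K$ and this process $X$. Write $R^r_k$ and $\rho^r_k$ for the quantities of that lemma with $u=\nu_k$.

\emph{Step 1: normalization.} Put $\tau:=h^{1/34}$ and $r_0:=h^{8/17}=\tau^{16}$. The radius $r$ will range over the numbers $2^ir_0\le2$, with integer $i\ge0$. There are $O(\ell)$ of them, and each satisfies
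\begin{equation}\label{scales}
\sqrt h/r\le\tau,\qquad h/r\le\tau^{18},\qquad r^{-2}\le\tau^{-32}.
\end{equation}
For $r\le1$ put $f^r_k:=g^r_k-g^{2r}_k$. By \eqref{g1},
\begin{equation}\label{fbound}
\|D^jf^r_k\|_\infty\lesssim r^{1-j}\qquad\text{for all }j\ge0 .
\end{equation}
Here and below, constants may depend on the order of differentiation. For a sequence $F=(F_k)$ of random functions, let $\langle F\rangle:=h\sum_{k<n}\E|F_{k+1}(X_k)|$. Define
\[
e_j:=1+\max_{r\le1}r^{j-3}\langle D^jf^r\rangle,\qquad \bar e_j:=\sum_{i=0}^{32}e_{j+i}.
\]
We have $g^r=f^r+f^{2r}+\dots+g^{\bar r}$, where $\bar r\in(1,2]$ is the largest radius. Therefore
\begin{equation}\label{gbound}
\langle D^jg^r\rangle\lesssim r^{3-j}e_j\qquad\text{for }j\ge3 .
\end{equation}

For a nonnegative quantity $a$ depending on $n$, let
\[
\ord a:=\limsup_{n\to\infty}\frac{\log(1+a)}{\log(1/\tau)} .
\]
Powers of $\ell$ do not affect the order. Put
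\[
B_j:=\sup_{i\ge j}\ord e_i,\qquad s:=\max\{0,\ B_3-18,\ B_4-2\}.
\]
The sequence $B_j$ is nonincreasing, and $0\le B_j\le32$ by \eqref{scales} and \eqref{fbound}. We shall show that $s=0$.

\emph{Step 2: the consistency error.} Let $\Delta^r_k:=(Q_k-K_k)g^r_{k+1}$ and
\[
c_j:=1+\max_r\ r^{j-1}\sum_{k<n}\E|D^j\Delta^r_k(X_k)| .
\]
The two kernels have the same mean. Taylor's formula at $X_k$, with \eqref{g1} for the remainder, gives
\[
\sum_{k<n}\E|D^j\Delta^r_k(X_k)|\lesssim h\langle D^{j+2}g^r\rangle+h\langle D^{j+3}g^r\rangle+\sum_{i=4}^{33}h^{i/2-1}\langle D^{j+i}g^r\rangle+h^{16}r^{-33-j}.
\]
Multiply by $r^{j-1}$. The first and last terms are then $\lesssim1$, by \eqref{g1} and \eqref{scales}. Using \eqref{gbound} for the others, we find $c_j\lesssim1+\tau^{18}e_{j+3}+\tau^2\bar e_{j+4}$. Hence
\begin{equation}\label{cbound}
\ord c_j\le s\qquad\text{for all }j\ge0 .
\end{equation}

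\emph{Step 3: the total defect.} The function $g^r_{k+1}$ is known at time $t_k$, and
\begin{equation}\label{drift}
Q_kg^r_{k+1}-g^r_k=\Delta^r_k-R^r_k-hL_k(X,\nu_k)
\end{equation}
as functions on $\R^d$. Evaluate at $X_k$, take expectations and sum over $k$. By \eqref{g1} and the optimality of $(X,\nu)$,
\begin{equation}\label{total}
V(Q)-V(K)+\sum_{k<n}\E\rho^r_k\le Cr+h+\sum_{k<n}\E|\Delta^r_k(X_k)|\le Crc_0 .
\end{equation}
In particular $\sum_k\E\rho^r_k\le Crc_0$, because $V(Q)\ge V(K)$.

\emph{Step 4: the energy estimate.} Fix $r\le1$ and a multi-index $\alpha$ of length $j\ge0$. We apply Lemma \ref{Lenergy} to $U_k:=\partial^\alpha f^r_k(X_k)$, with $M\lesssim r^{1-j}$ given by \eqref{fbound}. Subtract the identities \eqref{drift} for $r$ and $2r$, so that the running reward cancels, and differentiate. By \eqref{g2} and \eqref{total},
\[
S\lesssim r^{1-j}(c_0+c_j).
\]
Next, expand $U_{k+1}=\partial^\alpha f^r_{k+1}(X_{k+1})$ at $X_k$. By \eqref{scales} and \eqref{fbound},
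\[
\lambda\lesssim hr^{1-j}+\sum_{i=0}^{31}h^{i/2}r^{3-j-i}e_{j+i}+h^{16}r^{-31-j}\lesssim r^{3-j}\bar e_j .
\]
Lemma \ref{Lenergy} therefore gives
\begin{equation}\label{upper}
h\sum_{k<n}\E|U_{k+1}-\E_kU_{k+1}|\lesssim\sqrt h\,r^{2-j}\sqrt{\bar e_j(c_0+c_j)} .
\end{equation}

To bound the left side from below, put $z_k:=X_{k+1}-X_k$ and write
\[
U_{k+1}=\partial^\alpha f^r_{k+1}(X_k)+D\partial^\alpha f^r_{k+1}(X_k)\cdot z_k+T_k .
\]
Taylor's formula gives
\[
h\sum_{k<n}\E|T_k|\lesssim\sum_{i=2}^{32}h^{i/2}r^{3-j-i}e_{j+i}+h^{33/2}r^{-32-j}\lesssim\sqrt h\,r^{2-j}(\tau\bar e_{j+2}+1).
\]
By nondegeneracy, the bound on fourth moments and H\"older's inequality, $\E_k|p\cdot(z_k-\E_kz_k)|\ge C^{-1}\sqrt h|p|$ for every $p\in\R^d$. So the left side of \eqref{upper} is at least
\[
C^{-1}\sqrt h\,\langle D\partial^\alpha f^r\rangle-2h\sum_{k<n}\E|T_k| .
\]
Summing over $\alpha$ and maximizing over $r$, we obtain
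\begin{equation}\label{recursion}
e_{j+1}\lesssim\sqrt{\bar e_j(c_0+c_j)}+\tau\bar e_{j+2}\qquad(j\ge0).
\end{equation}

\emph{Step 5: conclusion.} Apply \eqref{cbound} and \eqref{recursion} to all indices at least $j$. This gives
\[
B_{j+1}\le\max\{(B_j+s)/2,\ B_{j+2}-1\}.
\]
Since $B_{j+2}-1<B_{j+1}$, we have $B_{j+1}\le(B_j+s)/2$. Starting from $B_0\le32$, we find
\[
B_3\le4+\tfrac78s,\qquad B_4\le2+\tfrac{15}{16}s .
\]
By the definition of $s$ this yields $s\le\frac{15}{16}s$, so $s=0$. Then $c_0\le C_\eps h^{-\eps}$ by \eqref{cbound}, and \eqref{total} with $r=r_0$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{LF}, Proposition \ref{Pcomp} applies to $K^{\rm F}$ and $K^{\rm E}$ in both orders. Hence $|Y^h_0-V^h_{\rm E}|\le C_\eps h^{8/17-\eps}$. We conclude by Section \ref{reduction} and Theorem \ref{T3}.
\end{proof}

\begin{Remark}
Suppose that Assumption \ref{A1} holds and $\sigma\sigma^\top$ is uniformly positive definite. The tree with increments $h\mu_k+\sqrt h\sigma_k\zeta$, where $\zeta$ is uniform on $\{-1,1\}^d$, is a nondegenerate stable scheme with the same first three moments as $K^{\rm E}$. So it also converges at the rate $h^{8/17-\eps}$.
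\end{Remark}

\section{The optimality of the rate}\label{s5}

We work with the data of Theorem \ref{T2} and write $\err_n(\Phi):=Y^{1/n}_0-V$. By \eqref{density}, the increments of the discrete chain are $\sqrt h\zeta$, where $\zeta$ has density $1+\frac12(x_1^2-1)+\frac u2(x_2^2-1)$ with respect to $N(0,I_2)$. The law of $\zeta_1$ is symmetric and does not depend on $u$, with $\E\zeta_1^2=2$ and $\E\zeta_1^4=9$. Its fourth cumulant is $-3$. The variable $\zeta_2$ is centered, with variance $1+u$.

Thus the first coordinate is a random walk in the scheme, and it is $\sqrt2W^1$ in the limit problem. We construct a statistic which detects the fourth cumulant. It is stable under perturbations of the path as long as certain approximate positions of the walk are held fixed. The controller records these positions, as they occur, in the volatility of the second coordinate.

\subsection{A reward for a single step size}

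\begin{Proposition}\label{Plower}
Let $\theta>8/17$. For arbitrarily large $n$ which are powers of two, there is a $1$-Lipschitz function $\Phi$ with $0\le\Phi\le n^{-8/17}$ and $\err_n(\Phi)\ge n^{-\theta}$.
\end{Proposition}

\begin{proof}
Fix an integer $N>10$ with $8/(17-10/N)<\theta$. Let $q$ be a large power of two, and put
\[
m:=q^N,\qquad n:=m^{17}q^{-10},\qquad J:=m^{14}.
\]
Divide $[0,1]$ into $J$ equal \emph{blocks}, and each block into $m^2$ \emph{cells} of length $m^{-16}$. A cell contains $mq^{-10}$ time steps. For a path $\x=(\x^{(1)},\x^{(2)})$, put $\xi_j(\x):=m^7\x^{(1)}_{j/J}$ for $0\le j\le J$.

We write $Z=O_*(a)$ if $\|Z\|_{L^p}\le C_pa$ for every $p<\infty$, uniformly in $q$ and in the indices. By Burkholder's inequality, a sum of $k$ martingale differences which are $O_*(a)$ is $O_*(\sqrt k\,a)$.

\emph{Step 1: the code.} Split the last $q^2$ cells of each block into $q$ groups of $q$ consecutive cells. For each group, let $\Sigma(\x)$ be the root mean square of the increments of $m^8\x^{(2)}$ over its cells. Read the bit $1$ if $\Sigma(\x)>1.2$, and $0$ otherwise. Identify $\{0,1\}^q$ with
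\[
\Lambda:=\{i/m:\ i\in\mathbb Z,\ -2^{q-1}\le i<2^{q-1}\}.
\]
The bits of block $j$ define a number $y_j(\x)\in\Lambda$, which depends only on the path up to time $j/J$. Put $y_0:=0$.

We control the discrete chain $X$ as follows. Just before the last $q^2$ cells of block $j$, let $z_j$ be a point of $\Lambda$ nearest to the current value of $m^7X^{(1)}$. Use the bits of $z_j$ as the values of $u$ on the $q$ groups, and use $u=0$ at all other times. Put $z_0:=0$ and $\xi_j:=\xi_j(\widehat X)$. Then
\begin{equation}\label{code}
\xi_j-z_j=O_*(q/m),\qquad \Sigma(\widehat X)^2-(1+u)=O_*(q^{-1/2}),
\end{equation}
where $u$ is the control used on the group. For the first estimate, the displacement over $q^2$ cells is $O_*(q/m)$, and the rounding error is $O_*(1/m+m^{15}2^{-q})$. For the second, the cell increments in a group are conditionally i.i.d., with second moment $1+u$ and bounded moments of each order.

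\emph{Step 2: the statistic.} For a polynomial $P$ of degree at most four, put $HP:=P-P''+\frac12P''''$. If $Z$ is symmetric with variance $2$, then
\begin{equation}\label{heat}
\E[(HP)(x+Z)]=P(x)+\frac{\E Z^4-12}{24}P'''' .
\end{equation}
Let $(T_1,T_2,T_3):=(m^6,m^2,1)$. Given any sequence $z=(z_j)$, define $P_0(x):=x^4/24$ and, for $1\le j\le J$,
\begin{gather*}
\tilde P_j:=HP_{j-1},\qquad c_{j,i}:=\tilde P_j^{(i)}(z_j),\\
\pi_j(x):=\sum_{1\le i\le3,\ T_i\mid j}c_{j,i}\frac{(x-z_j)^i}{i!},\qquad P_j:=\tilde P_j-\pi_j .
\end{gather*}
The polynomial $P_j$ depends only on $z_1,\dots,z_j$, and $P_j''''=1$. Since $T_3\mid T_2\mid T_1$,
\begin{equation}\label{reset}
P_j^{(i)}(x)=\frac{(x-z_j)^{4-i}}{(4-i)!}\qquad\text{whenever }T_i\mid j .
\end{equation}
For any sequence $\xi$ with $\xi_0=0$, put
\begin{equation}\label{Psi}
\Psi(z,\xi):=\sum_{j=1}^J\big[\tilde P_j(\xi_j)-P_{j-1}(\xi_{j-1})\big]
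=P_J(z_J)+\frac{(\xi_J-z_J)^4}{24}+\sum_{j=1}^J\pi_j(\xi_j).
\end{equation}
The second equality follows by telescoping, from \eqref{reset} and $T_1\mid J$.

\emph{Step 3: estimates for the discrete chain.} Take $z$ and $\xi$ as in Step 1. The increment $\xi_j-\xi_{j-1}$ is independent of the past at time $(j-1)/J$. It is symmetric and $O_*(1)$, with variance $2$ and fourth moment $12-3q^{10}m^{-3}$. Put $(\kappa_1,\kappa_2,\kappa_3,\kappa_4):=(q^2m^4,qm,1,1)$. We claim that
\begin{equation}\label{sizes}
P_j^{(i)}(\xi_j),\ \tilde P_j^{(i)}(\xi_j),\ c_{j,i}=O_*(\kappa_i)\qquad(1\le i\le4).
\end{equation}
This is clear for $i=4$. Let $i\le3$, and assume the claim for larger indices. By \eqref{heat}, the variables $\tilde P_j^{(i)}(\xi_j)-P_{j-1}^{(i)}(\xi_{j-1})$ are martingale differences. They are $O_*(\kappa_{i+1})$, since their Taylor expansions involve only higher derivatives of $P_{j-1}$ at $\xi_{j-1}$. If $T_i\mid j$, then $P_j^{(i)}(\xi_j)=O_*(1)$ by \eqref{reset} and \eqref{code}. Otherwise $\pi_j$ contains only powers of $x-z_j$ greater than $i$. Summing from the preceding multiple of $T_i$, we see that the first two variables in \eqref{sizes} are
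\[
O_*\Big(1+\sqrt{T_i}\,\kappa_{i+1}+\sum_{i<i'\le3}\frac{T_i}{T_{i'}}\,\kappa_{i'}(q/m)^{i'-i}\Big)=O_*(\kappa_i).
\]
The bound for $c_{j,i}$ follows by expanding $\tilde P_j^{(i)}$ at $\xi_j$. This proves \eqref{sizes}.

By \eqref{heat}, each term of the first sum in \eqref{Psi} has conditional mean $-q^{10}m^{-3}/8$. Each is $O_*(\kappa_1)$. Therefore
\begin{equation}\label{mean}
\Psi(z,\xi)=-\tfrac18q^{10}m^{11}+O_*(q^2m^{11}).
\end{equation}
Let $\mathcal G$ be the event on which:
\begin{itemize}
\item $\Sigma(\widehat X)<1.1$ for each group with $u=0$, and $\Sigma(\widehat X)>1.3$ for each group with $u=1$;
\item $|\xi_j-z_j|\le q^2/m$, $|c_{j,i}|\le q\kappa_i$ and $|P_j^{(i)}(\xi_j)|\le q\kappa_i$ for all $j$ and $1\le i\le4$;
\item $\Psi(z,\xi)\le-q^{10}m^{11}/9$.
\end{itemize}
The number of conditions is bounded by a fixed power of $q$. By \eqref{code}, \eqref{sizes}, \eqref{mean} and Markov's inequality with a large exponent, $\P(\mathcal G)\to1$ as $q\to\infty$. Let $\mathcal A$ be the set of paths taken by $\widehat X$ on $\mathcal G$, and define
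\[
\Phi(\x):=\big(m^{-8}/20-\operatorname{dist}(\x,\mathcal A)\big)_+ .
\]
This function is $1$-Lipschitz, $0\le\Phi\le n^{-8/17}$, and $Y^h_0\ge\P(\mathcal G)m^{-8}/20$.

\emph{Step 4: estimates for the diffusion.} Let $\nu\in\mathcal U$ be arbitrary. Put $z'_j:=y_j(X^\nu)$ and $\xi'_j:=\xi_j(X^\nu)$, and now build the polynomials $P_j$ from $z'$.

Suppose that $\Phi(X^\nu)>0$. Then $X^\nu$ is within $m^{-8}/20$ of a path in $\mathcal A$, whose associated sequences we call $z$ and $\xi$. The values of each $\Sigma$ on the two paths differ by less than $0.1$, so $z'=z$. Moreover $|\xi'_j-\xi_j|\le1/m$. The last expression in \eqref{Psi} gives
\[
|\Psi(z,\xi')-\Psi(z,\xi)|\le C+C\sum_{i=1}^3\frac J{T_i}\,q\kappa_i\,(q^2/m)^i\le Cq^7m^{11}.
\]
Hence, for large $q$, on the event $\{\Phi(X^\nu)>0\}$,
\begin{equation}\label{bad}
\Psi(z',\xi')\le-q^{10}m^{11}/10,\qquad \max_{1\le i\le4}|P_j^{(i)}(\xi'_j)|\le q^4m^4\quad\text{for all }j .
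\end{equation}

Multiply the $j$th term of the sum defining $\Psi(z',\xi')$ by the indicator that the second inequality in \eqref{bad} holds at $j-1$. Call the resulting sum $M$. The polynomial $P_{j-1}$ is known at time $(j-1)/J$. The increment $\xi'_j-\xi'_{j-1}$ has law $N(0,2)$ and is independent of the past at that time. By \eqref{heat}, $M$ is a sum of martingale differences, and
\[
\E M^2\le CJ(q^4m^4)^2=Cq^8m^{22}.
\]
On $\{\Phi(X^\nu)>0\}$ we have $M=\Psi(z',\xi')$. Chebyshev's inequality and \eqref{bad} give $\P(\Phi(X^\nu)>0)\le Cq^{-12}$, uniformly in $\nu$. Thus $V\le Cq^{-12}m^{-8}$, and for large $q$,
\[
\err_n(\Phi)\ge m^{-8}/40=n^{-8/(17-10/N)}/40\ge n^{-\theta}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

We use a gliding hump argument. Successively for $j\ge1$, take $(n,\Phi)$ from Proposition \ref{Plower} with $\theta=8/17+1/(2j)$, and put
\[
n_j:=2^jn,\qquad \Phi_j(\x):=4^{-j}\,\Phi\big(2^{j/2}(\x_{2^{-j}(1+\cdot)}-\x_{2^{-j}})\big).
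\]
The function $\Phi_j$ is $2^{1-3j/2}$-Lipschitz, and it depends only on the increments over $[2^{-j},2^{1-j}]$. By Brownian scaling, $\err_{n_j}(\Phi_j)=4^{-j}\err_n(\Phi)$. Put $n_0:=1$. Taking $n$ large enough at each stage, we ensure that
\[
n_j>n_{j-1},\qquad \err_{n_j}(\Phi_j)\ge\delta_j:=n_j^{-8/17-1/j},\qquad \|\Phi_j\|_\infty\le2^{-j-3}n_{j-1}^{-2}.
\]

The coefficients do not depend on the path. So both $V$ and $Y^h_0$ are additive for rewards which depend on the increments over nonoverlapping intervals with endpoints on the grid: one optimizes on each interval separately. We can therefore choose $\iota_j\in\{0,1\}$ successively so that
\[
\Big|\err_{n_j}\Big(\sum_{i\le j}\iota_i\Phi_i\Big)\Big|\ge\delta_j/2 .
\]
Indeed, the errors for the two choices of $\iota_j$ differ by at least $\delta_j$.

The function $\Phi_\infty:=\sum_i\iota_i\Phi_i$ is bounded and Lipschitz. The terms with $i>j$ change $\err_{n_j}$ by at most $2\sum_{i>j}\|\Phi_i\|_\infty\le n_j^{-2}/4\le\delta_j/4$. Hence $|\err_{n_j}(\Phi_\infty)|\ge\frac14n_j^{-8/17-1/j}$ for every $j$, which proves the theorem.\qed

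\appendix
\section{Proof of Lemma \ref{LF}}

Gaussian integration by parts in \eqref{density} gives
\[
\int\phi\,dK^{\rm F}_k=\E\big[\big(\phi+h\mu\cdot D\phi+\tfrac h2a_u\cdot D^2\phi\big)(\sigma_0W_h)\big]
\]
for polynomials and exponentials $\phi$; compare \cite[Lemma 3.1]{Tan}. The matrices $a_0$ and $a_u$ are bounded, since both lie between $0$ and $\sigma\sigma^\top$. So \eqref{K1} holds, the mean is $h\mu$, the second moment is $h\sigma\sigma^\top$, and the third moments are $O(h^2)$. For $K^{\rm E}_k$, the second moment is $h\sigma\sigma^\top+h^2\mu\mu^\top$ and the third moments are $O(h^2)$. Both schemes are nondegenerate for small $h$, because $\sigma\sigma^\top\ge a_0$.

It remains to prove \eqref{K2} for $K^{\rm F}$. Let $\mathcal N:=N(0,I_d)$, and let $p_0,p_1$ be the densities \eqref{density} for $(\omega,u)$ and $(\omega',u)$. Put $\eta:=|\omega-\omega'|$. The functions $\sigma_0$, $\beta$ and $A$ are bounded and Lipschitz in the path. So it suffices to show that $\mathcal W_2(p_0\mathcal N,p_1\mathcal N)\le C\eta$.

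For a polynomial vector field $F$, let $\partial^*F:=x\cdot F-\operatorname{div}F$. If $\partial^*F=p_1-p_0$, then the measures $p_t\mathcal N$, where $p_t:=(1-t)p_0+tp_1$, solve the continuity equation with velocity $F/p_t$. The $\mathcal W_2$ distance between the endpoints of such a curve is at most the time integral of the $L^2(p_t\mathcal N)$ norm of the velocity \cite[Theorem 8.3.1]{AGS}. As in Peyre \cite{Peyre}, the inequality $p_t\ge(1-t)p_0$ then gives
\begin{equation}\label{BB}
\mathcal W_2(p_0\mathcal N,p_1\mathcal N)^2\le4\int\frac{|F|^2}{p_0}\,d\mathcal N .
\end{equation}

Let $\beta_i,A_i$ be the coefficients of $p_i$. If $m_G<0$, then $p_0\ge c_G/2$ for $h\le h_0/2$. If $m_G=0$, then $\mu=0$, and $p_0\ge1/2$ provided that $\Tr A_0\le1$. In both cases, \eqref{BB} with $F:=\sqrt h(\beta_1-\beta_0)+\frac12(A_1-A_0)x$ gives the claim.

In the remaining case, $\mu=0$ and $1<\Tr A_0\le2$, and $p_0$ may vanish. Choose an orthonormal basis $(\mathbf e_i)$ in which $\mathbf e_1$ is an eigenvector for the largest eigenvalue of $A_0$. Then $p_0(x)\ge x_1^2/(2d)$. The difference $p_1-p_0$ is a linear combination of the polynomials $q_{ij}:=x_ix_j-\delta_{ij}$, with coefficients $O(\eta)$. We have
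\[
q_{1j}=\partial^*(x_1\mathbf e_j),\qquad q_{ij}=\partial^*\big(x_1^2x_i\mathbf e_j-x_1q_{ij}\mathbf e_1\big)\quad(i,j\ge2).
\]
All these vector fields are divisible by $x_1$. Hence we can choose $F$ with $|F(x)|\le C\eta|x_1|(1+|x|^2)$, and \eqref{BB} completes the proof.\qed

\end{document}
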